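\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{definition}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\Otil}{\tilde{O}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\load}{\operatorname{load}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Mate}{\textnormal{\textsc{Mate}}}
\newcommand{\Test}{\textnormal{\textsc{Test}}}
\renewcommand{\paragraph}[1]{\medskip\noindent\textbf{#1}}

\title{Faster Sublinear Algorithms for\\ $(1.5+\epsilon)$- and $(1+\epsilon)$-Approximate Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
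\maketitle

\begin{abstract}
Bhattacharya, Kiss and Saranurak [STOC'23] and Behnezhad, Roghani and Rubinstein [STOC'23] showed how to estimate the size of a maximum matching within a factor $1.5+\eps$ in $n^{2-\mathrm{poly}(\eps)}$ time. We reach the same factor in $\Otil(n^{1.5+\eps})$ time. The best factor known in about $n^{1.5}$ time was $1.958$, due to Mahabadi, Roghani and Tarnawski [ICALP'25].

For every integer $k\ge1$, we also obtain the factor $1+1/k+\eps$ in $\Otil(n^{2-2^{-k}})$ time. Both results hold for general graphs. They are purely multiplicative under adjacency-list queries, and have the unavoidable additive error $\eps n$ under adjacency-matrix queries.

On graphs of maximum degree $\Delta$, the same method achieves additive error $\eps n$ in $O_\eps(\Delta^{O(1/\eps)})$ time. This improves the exponent $O(1/\eps^2)$ of Yoshida, Yamamoto and Ito [STOC'09] to the optimal order, which was previously attained only for bipartite graphs and for fractional matchings.
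\end{abstract}

\section{Introduction}

How much of a graph must be read to estimate the size of its maximum matching? We study this question in the two standard query models.

\paragraph{The model.} The input is a simple graph $G$ with $n$ nodes, $m$ edges, maximum degree $\Delta$ and average degree $d$. Its maximum matching has size $\mu(G)$. An \emph{adjacency-matrix} query asks whether two given nodes are adjacent. An \emph{adjacency-list} query $(v,i)$ returns the $i^{th}$ neighbor of $v$, or $\perp$ if there is none. A number $\tilde\mu$ is an \emph{$(\alpha,\beta)$-approximation} if $\tilde\mu\le\mu(G)\le\alpha\tilde\mu+\beta$, and an \emph{$\alpha$-approximation} if this holds with $\beta=0$. An additive term is necessary in the matrix model, where detecting a single edge takes $\Omega(n^2)$ queries.

The accuracy parameters $\eps$ and $k$ are constants. Hidden factors may depend on them, and so may the power of $\log n$ hidden by $\Otil(\cdot)$. We write ``whp'' for ``with probability $1-1/\mathrm{poly}(n)$''.

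\paragraph{Previous Work.} Table~\ref{tab:summary} lists the bounds closest to ours. Behnezhad~\cite{Beh21} gave a $(2+\eps)$-approximation in near-linear time. The factor $2$ was first beaten, by a very small constant, in~\cite{BRRS23}. Bhattacharya, Kiss and Saranurak~\cite{BKS23a} then reached $1.5+\eps$. Their algorithms take $\Otil(n\Delta^{1-\Theta(\eps^2)})$ time in the list model, $\Otil(nd^{1-\Theta(\eps^2)})$ time if an additive error is allowed, and $\Otil(n^{2-\Theta(\eps^2)})$ time in the matrix model. Similar results were found independently in~\cite{BRR23a}, which also goes slightly below $1.5$ on bipartite graphs.

Later, \cite{BKS23b} obtained a $(1,\eps n)$-approximation in $n^{2-\Omega_\eps(1)}$ time in the matrix model. The saving in that exponent is not made explicit; it shrinks by a constant factor with each call made by McGregor's boosting procedure~\cite{McG05}. A list-model analogue was believed to hold (see the introduction of~\cite{BRR24}). In both models, the saving must tend to zero with $\eps$~\cite{BRR24,ABRR25}.

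The bounds of~\cite{BKS23a,BRR23a,BKS23b} are all barely subquadratic. In substantially less time, the best known result is a $1.958$-approximation in $\Otil(n^{1.5})$ time~\cite{MRT25}.

For graphs of small degree, Yoshida, Yamamoto and Ito~\cite{YYI12} gave a $(1,\eps n)$-approximation in $\Delta^{O(1/\eps^2)}$ time, and \cite{LRY17} gave a corresponding local computation algorithm. There is a lower bound of $\Delta^{\Omega(1/\eps)}$ for $\log^4n\le\Delta\le n^\eps$~\cite{BRR23b}. Cohen and Roghani~\cite{CR26} recently matched it for bipartite graphs and for fractional matchings, using continuous optimization. They left general graphs as their main open problem.

\begin{question}\label{q:main}
Can the factor $1.5+\eps$ be reached far below quadratic time? How fast can one approach the factor $1$ in general graphs?
\end{question}

\begin{table}[t]
\centering\footnotesize
\renewcommand{\arraystretch}{1.35}
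\begin{tabular}{|l|c|c|c|c|}
\hline
 & \multicolumn{2}{c|}{Adjacency List} & \multicolumn{2}{c|}{Adjacency Matrix}\\
\hline
 & Approx & Time & Approx & Time\\
\hline\hline
\cite{Beh21} & $2+\eps$ & $n$ & $(2,\eps n)$ & $n$\\
\hline
\cite{BRRS23} & $2-2^{-O(1/\eps)}$ & $n+\Delta^{1+\eps}$ & $(2-2^{-O(1/\eps)},o(n))$ & $n^{1+\eps}$\\
\hline
\cite{MRT25} & $1.958$ & $n^{1.5}$ & $(1.958,o(n))$ & $n^{1.5}$\\
\hline
\cite{BKS23a} & $1.5+\eps$ & $n\Delta^{1-\Theta(\eps^2)}$ & $(1.5,\eps n)$ & $n^{2-\Theta(\eps^2)}$\\
\hline
\cite{BKS23b} & & & $(1,\eps n)$ & $n^{2-\Omega_\eps(1)}$\\
\hline
\textbf{Theorem~\ref{thm:main}} & $1.5+\eps$ & $n+nd^{1/2+\eps}$ & $(1.5,\eps n)$ & $n^{1.5+\eps}$\\
\hline
\textbf{Theorem~\ref{thm:general}} & $1+1/k+\eps$ & $n+nd^{1-2^{-k}}$ & $(1+1/k,\eps n)$ & $n^{2-2^{-k}}$\\
\hline
\end{tabular}
\caption{Estimating $\mu(G)$ in general graphs. Running times are up to polylogarithmic factors.}
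\label{tab:summary}
\end{table}

\paragraph{Our Results.} Our first theorem replaces the saving $\Theta(\eps^2)$ by almost $1/2$ in all three bounds of~\cite{BKS23a}.

\begin{thm}\label{thm:main}
For every $\eps\in(0,1/2)$, one can compute whp
\begin{enumerate}
\item a $(1.5+\eps)$-approximation in $\Otil(n+nd^{1/2+\eps})$ time in the list model,
\item a $(1.5,\eps n)$-approximation in $\Otil(n+dn^{1/2+\eps})$ time in the list model, and
\item a $(1.5,\eps n)$-approximation in $\Otil(n^{1.5+\eps})$ time in the matrix model.
\end{enumerate}
\end{thm}

The second theorem covers the whole range of smaller factors.

\begin{thm}\label{thm:general}
Let $k\ge1$ be an integer and $\gamma=2^{-k}$. For every $\eps>0$, one can compute whp
\begin{enumerate}
\item a $(1+1/k+\eps)$-approximation in $\Otil(n+nd^{1-\gamma})$ time in the list model,
\item a $(1+1/k,\eps n)$-approximation in $\Otil(n+dn^{1-\gamma})$ time in the list model, and
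\item a $(1+1/k,\eps n)$-approximation in $\Otil(n^{2-\gamma})$ time in the matrix model.
\end{enumerate}
\end{thm}

For example, the factor $4/3+\eps$ takes $\Otil(n^{15/8})$ time. Taking $k=\Theta(1/\eps)$ gives a multiplicative $(1+\eps)$-approximation in $\Otil(n+nd^{1-2^{-O(1/\eps)}})$ time. This answers the list-model question of~\cite{BKS23a}, with an exponent that depends on $\eps$, as it must by~\cite{BRR24}.

The third theorem determines the order of the exponent for general graphs of bounded degree.

\begin{thm}\label{thm:bounded}
Suppose that we have list access to $G$ and know a degree bound $\Delta\ge2$.
\begin{enumerate}
\item With probability $0.9$, one can compute a $(1.5,\eps n)$-approximation in $O(\Delta^{2+\eps})$ time, and a $(1+1/k,\eps n)$-approximation in $\Delta^{k+1}\polylog\Delta$ time. In particular, a $(1,\eps n)$-approximation takes $C_\eps\Delta^{O(1/\eps)}$ time.
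\item There is a local computation algorithm that returns the mate of any given node in a matching $M$ using $C_\eps\Delta^{O(1/\eps)}$ queries in the worst case. The matching depends only on the input and a shared random tape, and $|M|\ge\mu(G)-\eps n$ with probability $0.9$.
\end{enumerate}
Here $C_\eps$ depends only on $\eps$, and the constant in the exponent is absolute.
\end{thm}

\paragraph{Our Techniques.} We separate the combinatorics from the sampling by means of a game with a constant number $T$ of rounds. In each round, a \emph{strategy} labels the nodes, the labels determine a set of \emph{wanted} edges, and a \emph{responder} returns a matching of wanted edges. Roughly, the responder promises that no edge is wanted and ignored more than $L$ times. Our strategies make progress with every edge they receive, so for large $L$ most nodes receive nothing in most rounds. A short augmenting path that survives must therefore keep using up the allowance of its edges. Slightly more than $2L$ rounds give the factor $1.5$, and $(k+1)L$ rounds give $1+1/k$.

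The main point is that \emph{the exponent of the running time depends only on the ratio $T/L$}, however large $L$ is. Our responder runs a random greedy matching with a weight on each edge, and multiplies the weights of ignored edges by about $\Delta^{1/L}$. A query to one round then costs about $\Delta^{1/L}$ times as much as a query to the previous round. The total is about $\Delta^{T/L}$.

For dense graphs we add a shortcut. If a label costs $Q$ times as much as it did at the start, we can still afford the labels of $n/Q$ random nodes. These suffice to raise the weights of the wanted edges to $1/Q$ at once. The exponent of $Q$ now only doubles every $L$ rounds.

Several ingredients are borrowed. Increasing the sampling weights of violated constraints goes back to Clarkson~\cite{Cla95}, and was used for matchings in~\cite{AG18,Ass24}. Rejecting an edge by a sequence of increasingly expensive tests comes from~\cite{KMNT20}. The local simulation of greedy matching follows~\cite{NO08,YYI12,ORRR12,Beh21}, and its truncation follows~\cite{LRY17}. Our second strategy combines random layering~\cite{McG05} with color coding~\cite{AYZ95}. The shortcut is inspired by~\cite{BRR23a,BKS23b}, where an implicitly given subgraph is sparsified with few membership queries; we implement it by peeling, in the style of~\cite{PR07}.

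\paragraph{Remarks.} We do not prove that the exponents in Theorems~\ref{thm:main} and~\ref{thm:general} are optimal. In particular, a $(1+\eps)$-approximation in $n^{2-\mathrm{poly}(\eps)}$ time remains open. Our hidden factors grow very quickly with $1/\eps$. Theorem~\ref{thm:bounded} thus gives the bound $(2\Delta)^{O(1/\eps)}$ asked for in~\cite{CR26} only when $\Delta$ is large in terms of $\eps$. For fixed $\eps$ and large $n$, this includes the whole range of the lower bound of~\cite{BRR23b}.

\section{Preliminaries}

\paragraph{Key Notations.} Logarithms are to base $2$. For an edge set $J$ and a node set $A$, let $J[A]$ be the edges of $J$ with both endpoints in $A$. For edge weights $w$, let $w(J)=\sum_{e\in J}w(e)$. A node is \emph{free} if it is unmatched. We assume that uniform and exponential random variables can be drawn in unit time.

To treat both models together, we work with a \emph{slot graph} $H=(V,E)$. This is a loopless multigraph on $N$ nodes, each of which has $D\ge 2$ slots. Every edge occupies one slot at each endpoint, and the other slots are empty. \emph{Probing} a slot returns the other endpoint of its edge, or $\perp$. We require that $N,D\le\mathrm{poly}(n)$, and that any two nodes are joined by at most $\xi=O(\log^2n)$ edges. We fix a maximum matching $M^*$ of $H$.

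We use one earlier algorithm as a black box.

\begin{thm}[\cite{Beh21}]\label{thm:beh}
In the list model, a $3$-approximation of $\mu(G)$ can be computed whp in $\Otil(n)$ time.
\end{thm}

\paragraph{Random greedy matching.} Let every edge $e$ of a set $J\subseteq E$ \emph{ring} at the times of an independent Poisson process of rate $r(e)$. An edge joins the greedy matching if it rings while both its endpoints are free. Let $F_\tau$ be the set of nodes left free by the rings before time $\tau$.

The procedure $\Mate(v,\tau)$ scans the rings at $v$ before time $\tau$, in order of time. For a ring of $uv$ at time $s$, it calls $\Mate(u,s)$. If that call returns $\perp$, it stops and returns $u$. If the scan reaches time $\tau$, it returns $\perp$. By induction over the rings, it returns the greedy mate of $v$ just before time $\tau$, or $\perp$ if $v\in F_\tau$.

Our rings will be hidden among other points that are also costly to scan. So suppose that each edge of $E$ carries an independent, time-homogeneous Poisson process of \emph{points} with independent marks. The edge and mark of a point determine whether it is a ring and how much it costs to scan. A scan may also pay a fixed amount per unit of time. Let $c(v)$ be the expected cost of scanning one unit of time at $v$, excluding recursive calls.

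\begin{lem}\label{lem:greedy}
Fix $\tau>0$, and let $X$ be the greedy matching at time $\tau$.
\begin{enumerate}
\item[(a)] $\tau\cdot\E[r(J[F_\tau])]\le\E|X|\le N/2$.
\item[(b)] The calls $\Mate(v,\tau)$ for all $v\in V$, together with their recursive calls, have expected total scanning cost at most $2\tau\sum_vc(v)$. No caching is assumed.
\end{enumerate}
\end{lem}

Part (b) is a weighted variant of the bounds in~\cite{YYI12,Beh21}. We prove the lemma in Appendix~\ref{app:greedy}.

\section{A Matching Game}\label{sec:game}

\begin{definition}
A \emph{$T$-round strategy} has a set $\Sigma$ of labels and a symmetric relation $\sim$ on $\Sigma$, where $T$ and $|\Sigma|$ are constants. In round $t$, it gives each node $v$ a label $\lambda_t(v)$. The set of \emph{wanted} edges is
\[J_t=\{uv\in E:\lambda_t(u)\sim\lambda_t(v)\}.\]
A responder, which cannot see the strategy's future coins, then returns a matching $X_t\subseteq J_t$. After round $T$, the strategy outputs a matching $M\subseteq X_1\cup\dots\cup X_T$.

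The strategy is \emph{local} if $\lambda_t(v)$ can be computed in $O(1)$ steps, each of which may look up a node's coins or its mate in some $X_s$ with $s<t$, and if the same holds for the mate of $v$ in $M$ with $s\le T$.
\end{definition}

\begin{definition}
A responder is \emph{$(L,\delta)$-fair} if there are random sets $Z_1,\dots,Z_T\subseteq V$ with the two properties below. An edge is called \emph{ignored} in round $t$ if it is in $J_t$ and has no endpoint in $Z_t$.
\begin{itemize}
\item[(F1)] $\E|Z_t|\le32\,\E|X_t|+\delta N$ for every $t$.
\item[(F2)] For every edge, the probability that it is ignored in more than $L$ rounds is at most $\delta$.
\end{itemize}
\end{definition}

The sets $Z_t$ are used only in the analysis. We assume throughout that $1/\delta$ is an integer. In both strategies below, each decision at a node depends on a constant-radius neighborhood in the union of the matchings received so far. This union has maximum degree at most $T$, so both strategies are local.

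\subsection{The Factor $3/2$ in Slightly More Than $2L$ Rounds}

\begin{lem}\label{lem:short}
Let $\theta\in(0,1]$, and let $L\ge1/\delta^2$ and $T=(2+\theta)L$ be integers. There is a local $T$-round strategy with $\E|M|\ge\frac23\mu(H)-421\delta N/\theta$ against every $(L,\delta)$-fair responder.
\end{lem}

\paragraph{The strategy.} Let $K=1/\delta$. We maintain a matching $M$ and a set of \emph{offers}, both initially empty. An offer is an edge $af$ with $a$ matched and $f$ free, and we say that $a$ \emph{holds} $f$. An offer is discarded as soon as its free endpoint becomes matched. A free node is \emph{full} if $K$ nodes hold it. An edge $ab\in M$ is \emph{ripe} if $a$ holds some $f$ and $b$ holds some $f'\ne f$.

In each round, every node draws a fresh uniform color from $[K]$. Two kinds of edges are wanted:
\begin{enumerate}
\item[(i)] edges between two free nodes;
\item[(ii)] edges $af$ such that $f$ is free and not full, $a$ is matched and holds at most one node, and $a$ holds no node with the color of $f$.
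\end{enumerate}
These conditions can be read off constant-size labels. On receiving $X_t$, we add its edges of kind (i) to $M$ and record its edges of kind (ii) as offers. Then each ripe edge $ab$ proposes one augmenting path $f,a,b,f'$ formed by two offers, with a fresh random priority. We augment $M$ along every proposal whose priority exceeds those of all other proposals that it intersects.

\begin{proof}[Proof of Lemma~\ref{lem:short}]
Matched nodes stay matched. A node holds at most two nodes, so at most $2N/K$ nodes are full at any time. A node is the free endpoint of at most $K$ offers in the whole game. Therefore $\sum_t|X_t|\le(K+1)N$.

A proposal intersects fewer than $2K$ others, so it is executed with probability at least $1/(2K)$. There are at most $N/2$ augmentations, and hence at most $KN$ proposals in expectation. An edge just inserted into $M$ by an augmentation is not ripe, because its formerly free endpoint holds nothing. So an edge that is ripe at the start of a round made a proposal in the previous round.

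Call round $t$ \emph{wasted} for $e\in M^*$ if an endpoint of $e$ is in $Z_t$, or if one of the following holds when the labels are assigned:
\begin{itemize}
\item an endpoint of $e$ is full or lies on a ripe edge;
\item one endpoint of $e$ holds exactly one node, which differs from the other endpoint of $e$ but has the same color.
\end{itemize}
The last event has probability at most $\delta$ for each endpoint. By (F1), the expected number of wasted rounds, summed over $M^*$, is at most
\[
32(K+1)N+\delta NT+2\delta NT+2KN+\delta NT\le70\delta NT,
\]
where we used $K\le\delta T$. Call $e\in M^*$ \emph{bad} if it has at least $\theta L/2$ wasted rounds, or is ignored more than $L$ times. By Markov's inequality, (F2) and $T\le3L$, the expected number of bad edges is at most $421\delta N/\theta$.

Now let $M$ be the final matching. We claim that every augmenting path of length $1$ or $3$ in $M\oplus M^*$ contains a bad edge. A path of length $1$ is wanted in every round. Each round is thus wasted for it or ignores it, so it is bad.

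Consider a path $f,a,b,f'$, and note that $f$ and $f'$ were always free. Let $s$ be the round in which $ab$ last entered $M$. One of its endpoints, say $a$, was free at the start of that round. Hence $fa$ is wanted in all rounds $t\le s$.

Next take a round $t>s$ that is wasted for neither $fa$ nor $bf'$. Call $a$ \emph{blocked} if it holds $f$ or holds two nodes, and call $b$ blocked if it holds $f'$ or holds two nodes. If both were blocked, then $ab$ would be ripe. So one of them is not blocked, and its edge in $M^*$ is wanted by rule (ii).

Thus every round either ignores or is wasted for one of $fa$ and $bf'$. If neither edge were bad, we would get $T<2L+\theta L$, a contradiction. This proves the claim.

Every other component of $M\cup M^*$ has at most $3/2$ times as many edges of $M^*$ as of $M$. Hence $\mu(H)-\frac32|M|$ is at most the number of bad edges.
\end{proof}

\subsection{The Factor $1+1/k$ in $(k+1)L$ Rounds}

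\begin{lem}\label{lem:long}
For all $k\ge1$ and $\delta$, there are an integer $L$ and a local strategy with $T=(k+1)L$ rounds such that $\E|M|\ge\frac{k}{k+1}\mu(H)-39\delta N$ against every $(L,\delta)$-fair responder.
\end{lem}

\paragraph{The strategy.} Let $\ell=1/\delta$, and take $2\ell^2/\delta$ colors. A \emph{pattern} is a sequence $\pi=(c_1,\dots,c_{2j})$ of distinct colors with $1\le j\le\ell$. Let $R$ be the number of patterns, and set
\[
K=L_0=R/\delta,\qquad Q=\ell RK^\ell/\delta,\qquad L=QL_0/\delta.
\]
We split the game into \emph{epochs} of $L_0$ rounds. The matching $M$ starts empty and changes only at the ends of epochs.

At the start of an epoch, every node draws a fresh uniform color. For each pattern $\pi=(c_1,\dots,c_{2j})$, we start a new forest $\mathcal F_\pi$ whose roots are the free nodes of color $c_1$. For $1\le i\le j$, we use the following terms with respect to $\pi$.
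\begin{itemize}
\item A node $v\in\mathcal F_\pi$ of color $c_{2i-1}$ is \emph{full} if it has $K$ children, and \emph{open} otherwise.
\item A node $u\notin\mathcal F_\pi$ of color $c_{2i}$ is \emph{available} if either $i=j$ and $u$ is free, or $i<j$ and $u$ has a mate of color $c_{2i+1}$.
\end{itemize}
An edge $vu$ is wanted if, for some $\pi$ and $i$, the node $v$ is open with color $c_{2i-1}$ and $u$ is available with color $c_{2i}$. Again, constant-size labels suffice.

When we receive this edge, we make $u$ a child of $v$ in every such forest. If $i<j$, we also make the mate of $u$ a child of $u$. If $i=j$, we call $u$ a \emph{sink}. These updates do not conflict, since $X_t$ is a matching and a non-root node in an odd position enters the forest only together with its mate.

Every root-to-sink path is an augmenting path. At the end of the epoch, each tree that contains a sink proposes one such path. We go through the patterns in a fixed order, and accept each proposal that is disjoint from those accepted for earlier patterns. Then we augment $M$ along the accepted paths.

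\begin{proof}[Proof of Lemma~\ref{lem:long}]
Every received edge adds a node to some forest. So at most $RN$ edges are received per epoch, and $\sum_t|X_t|\le\delta NT$. By (F1),
\begin{equation}\label{eq:Z}
\sum_t\E|Z_t|\le33\delta NT.
\end{equation}
At any time, at most $RN/K=\delta N$ nodes are full in some forest.

Call an epoch \emph{productive} if some forest ends it with at least $\delta N/R$ sinks. A tree has at most $K^\ell$ sinks, so this forest makes at least $\delta N/(RK^\ell)$ disjoint proposals. Each accepted path meets at most $2\ell$ of them. Thus $|M|$ grows by at least $N/(2Q)$. There are therefore at most $Q$ productive epochs, and they contain at most $QL_0\le\delta T$ rounds.

Fix an epoch, and let $M'$ be the matching at its start. The set $M'\oplus M^*$ contains at least $\mu(H)-|M'|-\delta N$ disjoint augmenting paths with at most $2\ell$ nodes each. Orient each of them before the colors are drawn. A path repeats a color with probability at most $\delta$. So the number $B$ of paths that do so has $\E B\le\delta N$. Every other path spells a pattern.

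Suppose that the epoch is not productive, and let $t$ be one of its rounds. At most $\delta N$ of the paths end in a sink of their own pattern, and at most $\delta N$ contain a full node. Take any remaining path, with pattern $\pi$. Its first node is in $\mathcal F_\pi$ and its last node is not. Its first node $u$ outside $\mathcal F_\pi$ is in an even position, because a node in an even position enters together with its successor. Then $u$ is available and its predecessor is open. The edge between them belongs to $M^*$ and is wanted.

The final matching $M$ has $|M|\ge|M'|$. Hence round $t$ ignores at least
\[\mu(H)-|M|-3\delta N-B-|Z_t|\]
edges of $M^*$. In a round of a productive epoch, the same bound holds after subtracting $N$. We sum over all rounds and take expectations. By \eqref{eq:Z} and (F2),
\[
T\bigl(\mu(H)-\E|M|\bigr)-38\delta NT\le L\mu(H)+\delta NT.
\]
Dividing by $T=(k+1)L$ proves the lemma.
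\end{proof}

\section{A Schematic Algorithm}\label{sec:schematic}

We now describe a fair responder, and postpone its running time to Section~\ref{sec:impl}. Fix $L$, $\delta$ and a local strategy with $T=(g+\theta)L$ rounds, where $g\ge2$ is an integer and $\theta\in[0,1]$. Put
\[
\gamma=\frac1{2^{g-1}(1+\theta)},\qquad\zeta=\frac{\delta}{45}.
\]

\paragraph{Parameters.} Round $t$ consists of $b_t$ \emph{steps}, numbered $h_{t-1}+1,\dots,h_t$, where $h_t=b_1+\dots+b_t$. It also has a \emph{starting weight} $\rho_t$. There are two modes.
\begin{itemize}
\item \emph{Sparse mode.} Let $b=\lceil(\log D)/L\rceil+\lceil\log(T/\delta)\rceil$. Set $b_t=b$ and $\rho_t=2^{-Lb}$ for all $t$.
\item \emph{Dense mode.} Let $b=\lceil\gamma(\log N)/L\rceil+\lceil\log(T/\delta)\rceil$. Set $b_t=b$ for $t\le2L$, and $b_t=2b_{t-L}$ for $t>2L$. Set $\rho_t=2^{-\max\{Lb,\,h_{t-1}\}}$.
\end{itemize}
In dense mode, $h_{s+L}-h_s=Lb$ for $s\le L$, and $h_{s+L}=2h_s$ for $s\ge L$. So in both modes, $b_t$ is nondecreasing, $\rho_t\le\rho_1$, and
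\begin{equation}\label{eq:schedule}
\rho_t\cdot2^{b_t+\dots+b_{t+L-1}}=1.
\end{equation}
In dense mode, we also have $h_T=2^{g-1}(1+\theta)Lb=Lb/\gamma$. With $\kappa=1+\rho_1D$, this gives
\begin{align}
\text{sparse mode:}\quad&2^{h_T}=O(D^{T/L}),\qquad\kappa\le2;\label{eq:sparse}\\
\text{dense mode:}\quad&2^{h_T}=O(N),\qquad\kappa\le1+DN^{-\gamma},\qquad\rho_t2^{h_{t-1}}\le1.\label{eq:dense}
\end{align}

\begin{definition}
A \emph{seed} for round $t$ is a random function $\psi_t:E\to[0,\rho_t]$, together with a set $Y_t\subseteq V$ and a fractional matching $x_t\le\psi_t$ supported on $J_t$, such that:
\begin{itemize}
\item[(S1)] $\psi_t(e)$ can be evaluated from the endpoints of $e$ in $O(1)$ time, and $\E[\psi_t(E)]=O(N)$;
\item[(S2)] $\psi_t(e)=\rho_t$ for every $e\in J_t$ with no endpoint in $Y_t$;
\item[(S3)] $\E|Y_t|\le10\,\E[x_t(E)]+12\zeta N$.
\end{itemize}
\end{definition}

Only $\psi_t$ is ever computed. In sparse mode, $\psi_t\equiv\rho_t$, $Y_t=\emptyset$ and $x_t=0$ form a seed, since $\rho_t\le1/D$. Seeds for dense mode are built in Lemma~\ref{lem:seed}.

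The responder appears in Figure~\ref{fig:alg}. At each step, the implementation will declare some nodes \emph{slow}. Let $S_t$ be the set of nodes that are slow at some step of round $t$.

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.93\textwidth}
Set $w_0\equiv0$. For $t=1,\dots,T$, write $h=h_{t-1}$ and do the following.
\begin{enumerate}
\item Given the labels $\lambda_t$, obtain a seed. Set $r_t(e)=\max\{w_h(e),\psi_t(e)\}$ for all $e\in E$.
\item Run random greedy matching on $J_t$ with rates $r_t$ and fresh randomness, until time $2^{b_t}$. Call the result $\tilde X_t$.
\item For $j=1,\dots,b_t$, let $A_{h+j}$ be the set of nodes that are free in this run at time $2^j$ and are not slow at step $h+j$. For all $e\in E$, set
\[w_{h+j}(e)=r_t(e)\cdot2^{|\{i\,:\,h<i\le h+j,\ e\in J_t[A_i]\}|}.\]
\item Return the set $X_t$ of edges of $\tilde X_t$ with no endpoint that is slow at step $h_t$.
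\end{enumerate}
\end{minipage}}
\caption{The schematic responder.}\label{fig:alg}
\end{figure}

\begin{lem}\label{lem:weight}
For all $i$ and $t$, both $\E[w_i(E)]$ and $\E[r_t(E)]$ are $O(h_TN)$.
\end{lem}

\begin{proof}
Each seed adds $O(N)$ to the expected total weight, by (S1). Step $h+j$ of round $t$ adds at most $2^{j-1}r_t(J_t[A_{h+j}])$. By Lemma~\ref{lem:greedy}(a) with $\tau=2^j$, this has expectation at most $N/4$.
\end{proof}

\begin{lem}\label{lem:fair}
If $\E|S_t|\le\zeta N$ for all $t$, then the responder is $(L,\delta)$-fair.
\end{lem}

\begin{proof}
Let $Z_t=Y_t\cup V(\tilde X_t)\cup S_t$. The edges incident on $V(\tilde X_t)$ have total $x_t$-value at most $2|\tilde X_t|$. On the other edges of $J_t$, we use $x_t\le r_t$ and Lemma~\ref{lem:greedy}(a). Together these give $\E[x_t(E)]\le3\,\E|\tilde X_t|$. By (S3) and $|\tilde X_t|\le|X_t|+|S_t|$,
\[
\E|Z_t|\le32\,\E|\tilde X_t|+13\zeta N\le32\,\E|X_t|+45\zeta N.
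\]
This is (F1).

Suppose that $e$ is ignored in round $t$. Then $r_t(e)\ge\rho_t$ by (S2). Both endpoints of $e$ lie in every set $A_i$ of that round, so $w_{h_t}(e)=2^{b_t}r_t(e)$. Weights never decrease, and $b_t$ is nondecreasing. By \eqref{eq:schedule}, the weight of $e$ is therefore at least $1$ once it has been ignored $L$ times. To be ignored in a later round, it must be wanted and never ring. Given the past, this has probability at most $\exp(-2^b)\le\delta/T$. A union bound over the rounds gives (F2).
\end{proof}

\section{Implementation}\label{sec:impl}

All three main theorems follow from the next statement, in which a probe takes unit time.

\begin{prop}\label{prop:slot}
Let $\eps\in(0,1/2)$ and $k\ge1$. Let $(\alpha,\gamma^*,\beta)$ be either $(\frac23,\frac12-\eps,2+\eps)$ or $(\frac k{k+1},2^{-k},k+1)$. Given a slot graph $H$, one can compute a number that lies in $[\alpha\mu(H)-\eps N,\ \mu(H)]$ with probability $0.9$, within either of the following time bounds:
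\[
\text{(i)}\ \ \Otil(N+DN^{1-\gamma^*}),\qquad\qquad\text{(ii)}\ \ D^\beta\polylog D.
\]
\end{prop}

\subsection{Simulating the Responder Locally}

We store the seeds and evaluate everything else on demand. Let $i=h_{t-1}+j$ be a step of round $t$. A \emph{step-$i$ query} at $v$ returns $\lambda_t(v)$ and says whether $v$ is slow at step $i$. If $v$ is not slow, it also returns the greedy mate of $v$ at time $2^j$, or $\perp$. Given $w_{i-1}(e)$, two such queries determine $w_i(e)$. Two step-$h_t$ queries determine the mate of a node in $X_t$.

Fix a round $t$, and write $h=h_{t-1}$ and $W=2^h\rho_1$. A weight at most doubles in each step, so $r_t\le W$.

\paragraph{Step 1: Representing the rings.} Let $\Pi_t$ be a fresh Poisson process of unit intensity on $E\times(0,\infty)\times(0,W]$. A point $(e,s,z)$ is a ring of $e$ at time $s$ iff $e\in J_t$ and $z\le r_t(e)$. This gives the rates required in Figure~\ref{fig:alg}.

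We first measure the \emph{cost} of a computation as its number of elementary operations, with one exception. Advancing a scan of $\Pi_t$ at a node by time $s$, to the next point or to the end of the scan, is charged $1+sDW$. Results of calls are not cached. The cost of a query is thus a function of the random objects alone, and does not depend on earlier queries.

\paragraph{Step 2: Recognizing the rings.} Computing $r_t(e)$ for every point would be too expensive, so we reject points early. Let $\Psi=\psi_1+\dots+\psi_t$. For $0\le i<h$,
\[
U_i(e):=2^{h-i}\bigl(w_i(e)+\Psi(e)\bigr)\ \ge\ r_t(e),
\]
because at most $h-i$ doublings take place between step $i$ and round $t$. The procedure $\Test(e,z)$ works as follows.
\begin{enumerate}
\item For $i=0,\dots,h-1$: if $z>U_i(e)$, reject. Otherwise, compute $w_{i+1}(e)$ by step-$(i+1)$ queries at the endpoints of $e$.
\item If $z>r_t(e)$, reject. Otherwise, compute $\lambda_t$ at both endpoints, and accept iff $e\in J_t$.
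\end{enumerate}
It accepts exactly the rings.

\paragraph{Step 3: Answering a query.} For a step-$(h+j)$ query at $v$, we compute $\lambda_t(v)$ and run $\Mate(v,2^j)$, applying $\Test$ to each scanned point. If the cost of this run is about to exceed a budget $B_{h+j}$, we abort it and declare $v$ slow at this step.

\begin{lem}\label{lem:cost}
The budgets can be chosen so that $\E|S_t|\le\zeta N$ for all $t$, and every step-$i$ query has worst-case cost $h_T^{O(1)}\cdot2^i\kappa$.
\end{lem}

\begin{proof}
We define numbers $1=P_0\le P_1\le\dots\le P_T$ such that a step-$i$ query in round $t$ always costs at most $P_t2^i\kappa$. Suppose that this has been done for the rounds before $t$. By locality, a label $\lambda_t(v)$ costs $O(P_{t-1}2^h\kappa)$.

Condition on everything that precedes $\Pi_t$. Let $c(v)$ be the expected cost per unit of time of scanning $v$. It includes the tests and an $O(1)$ overhead per point for starting a recursive call. The procedure $\Test(e,z)$ makes step-$(i+1)$ queries only if $z\le U_i(e)$, and computes the labels $\lambda_t$ only if $z\le r_t(e)$. Integrating over $z$, we get
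\[
\sum_vc(v)=O\Bigl(NDW+\sum_{i=0}^{h-1}U_i(E)\cdot P_{t-1}2^{i+1}\kappa+r_t(E)\cdot P_{t-1}2^h\kappa\Bigr).
\]
We have $DW\le2^h\kappa$. By Lemma~\ref{lem:weight} and (S1), $\E[U_i(E)]=O(2^{h-i}h_TN)$. Removing the conditioning gives
\[
\E\sum_vc(v)=O\bigl(P_{t-1}h_T^2\,2^h\kappa N\bigr).
\]
By Lemma~\ref{lem:greedy}(b), an unaborted run of $\Mate(v,2^j)$ from a uniformly random node $v$ has expected cost $O(P_{t-1}h_T^22^{h+j}\kappa)$.

Set $B_{h+j}=CP_{t-1}h_T^32^{h+j}\kappa$ for a large constant $C$. By Markov's inequality, at most $\zeta N/h_T$ nodes are slow at each step in expectation. Hence $\E|S_t|\le\zeta N$. We may take $P_t=O(P_{t-1}h_T^3)$. Since $T$ is a constant and $h_T\ge2$, we get $P_T=h_T^{O(1)}$.
\end{proof}

\paragraph{Step 4: Generating the randomness.} It remains to turn cost into running time. A node's coins are drawn when first needed, and then stored. For each round and each node $v$ that we encounter, we keep a \emph{frontier} time, initially $0$. We also keep a search tree of known points at $v$, which includes all points up to the frontier.

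To advance the frontier, we generate candidate times at rate $DW$. Each candidate gets a uniform slot of $v$ and a uniform mark in $(0,W]$, and we probe that slot. We discard the candidate if the slot is empty, or if the frontier of the other endpoint has already passed its time. Otherwise, we store the point at both endpoints. The frontier moves only as far as the current scan needs. Parallel edges need not be told apart, since weights depend only on endpoints.

This reveals each part of $\Pi_t$ at most once. By independence of disjoint parts, the points have the right distribution. Advancing by time $s$ takes $sDW$ probes in expectation, which is covered by its charge. So the expected running time is within a constant factor of the cost, apart from the logarithmic overhead of the search trees.

\subsection{Computing a Seed in Dense Mode}

\begin{lem}\label{lem:seed}
If each label $\lambda_t(v)$ can be computed at cost at most $q$, then a seed for round $t$ can be built in expected time $\Otil(N+\rho_tN(D+q))$.
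\end{lem}

\begin{proof}
We drop the subscript $t$. Since we cannot afford all the labels, we make a \emph{copy} $(v,\sigma)$ of each node $v$ for each $\sigma\in\Sigma$. The copy $(v,\lambda(v))$ is called \emph{true}. Each copy has a value $p(v,\sigma)\le\rho$, and we define
\[
\load(v,\sigma)=\sum_{uv\in E:\ \lambda(u)\sim\sigma}\min\{p(v,\sigma),\,p(u,\lambda(u))\}.
\]

\emph{Raising the values.} Let $I\ge0$ be the least integer with $\rho2^{-I}\le1/D$. Initially, all copies are active and have value $\rho2^{-I}$, so all loads are at most $1$. We repeat the following $I=O(\log n)$ times. Estimate every load within $\pm1/2$, permanently freeze each active copy whose estimate exceeds $2$, and double the values of the copies that remain active.

Suppose that the estimates are accurate. A copy that remains active has load at most $5/2$ before the doubling, and at most $5$ after it. The load of a frozen copy never changes again, because only values at least as large as its own can increase. So all loads stay at most $5$, and frozen copies have load at least $1$. At the end, every active copy has value $\rho$.

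To get the estimates in one iteration, sample each node independently with probability $\phi=\min\{1,C\xi\rho\log n\}$, for a large constant $C$. Compute the label of each sampled node and probe all its slots. Add its contributions, divided by $\phi$, to the estimates for the copies of its neighbors. If $\phi=1$, the estimates are exact. Otherwise, each is a sum of independent terms in $[0,1/(C\log n)]$ whose mean is the load, which is at most $5$. By Chernoff bounds, all estimates are accurate whp. An iteration has expected cost $O(N+\phi N(D+q))$.

\emph{Discarding copies.} With the final values, define
\[
\vol(v,\sigma)=\sum_{uv\in E}\ \sum_{\sigma'\sim\sigma}\min\{p(v,\sigma),\,p(u,\sigma')\}.
\]
Exchanging the order of summation gives
\[
\sum_v\vol(v,\lambda(v))=\sum_{u,\sigma'}\load(u,\sigma')\le5|\Sigma|N.
\]
So at most $\zeta N$ true copies have volume above $\Lambda=5|\Sigma|/\zeta$.

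No labels are needed to evaluate a term of a volume. We estimate all volumes by probing each slot independently with probability $\min\{1,C\rho\log n\}$, in expected time $\Otil(N+\rho ND)$. We \emph{keep} the copies whose estimate is at most $2\Lambda$. By Chernoff bounds, whp all copies of volume at most $\Lambda$ are kept, and all kept copies have volume at most $4\Lambda$.

\emph{The seed.} Let $\psi(uv)$ be the maximum of $\min\{p(u,\sigma'),p(v,\sigma)\}$ over kept copies $(u,\sigma')$ and $(v,\sigma)$ with $\sigma'\sim\sigma$, or $0$ if there are none. This takes $O(1)$ table lookups. The total $\psi(E)$ is at most the total volume of the kept copies, which is at most $4\Lambda|\Sigma|N$. Let $Y$ be the set of nodes whose true copy is frozen or not kept. Then (S2) holds.

Give each $uv\in J$ the value $\frac15\min\{p(u,\lambda(u)),p(v,\lambda(v))\}$. The total at a node is one fifth of the load of its true copy. So this is a fractional matching, of size at least $f/10$ if $f$ true copies are frozen. Obtain $x$ by deleting the edges at the at most $\zeta N$ nodes whose true copy is not kept. Then $x\le\psi$, and
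\[|Y|\le f+\zeta N\le10\,x(E)+11\zeta N.\]

Finally, choose $C$ so that some estimate fails with probability at most $\zeta/D$. In that event, put $x=0$. Property (S2) still holds, and so do the bounds $\psi(E)\le ND$ and $|Y|\le N$. Taking expectations gives (S1) and (S3).
\end{proof}

\paragraph{Proof of Proposition~\ref{prop:slot}.} For $\alpha=2/3$, we use the strategy of Lemma~\ref{lem:short} with a rational $\theta\le\eps$. Then $\gamma=1/(2+2\theta)\ge1/2-\eps$ and $T/L\le2+\eps$. For the other triple, we use Lemma~\ref{lem:long}, so that $\gamma=2^{-k}$ and $T/L=k+1$. By Lemmas~\ref{lem:fair} and~\ref{lem:cost}, the responder is fair. For a small enough constant $\delta$, we therefore have $\E|M|\ge\alpha\mu(H)-\eps N/4$.

In dense mode, we build the seeds in order of rounds. By Lemma~\ref{lem:cost}, a label in round $t$ costs $q=\Otil(2^{h_{t-1}}\kappa)$. By Lemma~\ref{lem:seed} and \eqref{eq:dense}, each seed takes expected time $\Otil(N\kappa)$. A query for a mate in $M$ costs $\Otil(2^{h_T}\kappa)=\Otil(N\kappa)$ as well, and $N\kappa\le N+DN^{1-\gamma}$. In sparse mode, there is nothing to build, and by \eqref{eq:sparse} a mate query costs $D^{T/L}\polylog D$.

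Since $|M|\le N/2$, we have $|M|\ge\alpha\mu(H)-\eps N/2$ with probability at least $\eps/2$. We run $O(1/\eps)$ independent games, so that one of them achieves this with probability $0.97$. In each game, we query $O(1)$ random nodes, enough to estimate all the sizes $|M|$ within $\pm\eps N/8$ with probability $0.97$. We output the largest estimate minus $\eps N/8$, or $0$ if this is negative. To make the time bound hold in the worst case, we stop at a large constant multiple of it. This adds at most $0.03$ to the failure probability.\qed

\subsection{Adjacency-Matrix Queries}

\paragraph{Proof of part 3 of Theorems~\ref{thm:main} and~\ref{thm:general}.} The adjacency matrix is a slot graph with $N=D=n$: slot $u$ of node $v$ holds the edge $uv$ if it exists. Apply Proposition~\ref{prop:slot}(i) with $\eps$ reduced by a constant factor, and take the median of $O(\log n)$ runs.\qed

\subsection{Adjacency-List Queries}

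We build a slot graph by two standard reductions: removing nodes of high degree, and contracting random sets of nodes (see, e.g.,~\cite{AKLY16}). Let $\eta$ be a sufficiently small constant multiple of $\eps$.

\paragraph{Step 1: Preprocessing.} We find all degrees by binary search, in $\Otil(n)$ time, and may assume $m>0$. We then choose a number $\nu\ge\mu(G)$. For the additive guarantees, we take $\nu=n$. For the multiplicative ones, Theorem~\ref{thm:beh} gives $\mu(G)\le\nu\le3\mu(G)$ whp.

\paragraph{Step 2: Removing nodes of high degree.} Let $V_{high}$ be the set of nodes of degree more than $2\nu$, and let $G'=G-V_{high}$. Then
\begin{equation}\label{eq:high}
\mu(G)=\mu(G')+|V_{high}|.
\end{equation}
Indeed, if $\deg(v)>2\mu(G)$, then every matching of $G-v$ leaves a neighbor of $v$ free, and so $\mu(G-v)=\mu(G)-1$. Deleting $v$ lowers the other degrees by at most one, so the argument can be repeated.

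\paragraph{Step 3: Contracting.} We put each node of $G'$ into one of $N=\lceil\nu/\eta\rceil$ buckets, uniformly and independently. Let $D=1+\lceil2m/(\eta\nu)\rceil$. A bucket is \emph{heavy} if the degrees in $G$ of its members sum to more than $D$. There are at most $\eta\nu$ heavy buckets.

The nodes of $H$ are the buckets, and its edges are the edges of $G'$ between distinct non-heavy buckets. The slots of a non-heavy bucket are the concatenated adjacency lists of its members, padded to length $D$. A slot counts as empty if it does not hold an edge of $H$. Using prefix sums of the degrees, a probe takes one list query and $O(\log n)$ time.

\begin{claim}\label{cl:contract}
With probability $0.9-o(1)$, any two nodes of $H$ are joined by $O(\log^2n)$ edges, and $\mu(G')-41\eta\nu\le\mu(H)\le\mu(G')$.
\end{claim}

\begin{proof}
Fix a vertex cover of $G'$ with at most $2\nu$ nodes. Every neighborhood in $G'$ also has at most $2\nu$ nodes. Whp, each of these sets has $O(\log n)$ nodes in each bucket. Every edge has an endpoint in the cover, so two buckets are joined by $O(\log^2n)$ edges.

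A matching of $H$ is a matching of $G'$. Conversely, fix a maximum matching of $G'$. For each of its edges, the probability that an endpoint shares its bucket with another matched node is at most $4\nu/N\le4\eta$. With probability $0.9$, this affects at most $40\eta\nu$ edges. At most $\eta\nu$ of the other edges meet a heavy bucket, and the rest form a matching of $H$.
\end{proof}

\paragraph{Proof of parts 1 and 2 of Theorems~\ref{thm:main} and~\ref{thm:general}.} We apply Proposition~\ref{prop:slot}(i) to $H$ with accuracy $\eta^2$, and add $|V_{high}|$ to the result. By \eqref{eq:high} and Claim~\ref{cl:contract}, the output lies in $[\alpha\mu(G)-43\eta\nu,\ \mu(G)]$ with probability $0.8-o(1)$. The median of $O(\log n)$ runs lies there whp. This is the required guarantee for either choice of $\nu$.

The running time is
\[\Otil(n+DN^{1-\gamma^*})=\Otil(n+m/\nu^{\gamma^*}).\]
For $\nu=n$, this is $\Otil(n+dn^{1-\gamma^*})$. For part 1, note that $G$ has a vertex cover of size at most $2\mu(G)$, so $m\le2n\mu(G)$ and $\nu\ge d/4$. The time is therefore $\Otil(n+nd^{1-\gamma^*})$.\qed

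\subsection{Graphs of Bounded Degree}

\paragraph{Proof of Theorem~\ref{thm:bounded}.} The adjacency lists form a slot graph with $N=n$ and $D=\Delta$. Part 1 is Proposition~\ref{prop:slot}(ii), with $\eps$ reduced by a constant factor. Its last sentence follows by taking $k=\lceil1/\eps\rceil$, since $\mu(G)/(k+1)\le\eps n/2$.

For part 2, play the strategy of Lemma~\ref{lem:long} in sparse mode, with $k=\lceil10/\eps\rceil$ and $\delta\le\eps/780$. Then $\E[\mu(G)-|M|]\le\eps n/10$, and Markov's inequality gives the bound on $|M|$.

The shared tape specifies the coins of every node and the Poisson points of every pair of nodes. We replace Step 4 by letting each call of $\Mate$ read the whole adjacency list of its node and look up the corresponding points on the tape. No state is then kept between queries. The number of calls is at most the cost, so by Lemma~\ref{lem:cost} a mate query makes at most $\Delta^{k+2}\polylog\Delta$ list queries.\qed

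\appendix
\section{Proof of Lemma~\ref{lem:greedy}}\label{app:greedy}

At time $s$, the matching grows at rate $r(J[F_s])$. Thus $\E|X|=\int_0^\tau\E[r(J[F_s])]\,ds$. The integrand is nonincreasing, which gives (a).

For (b), we use an induction in the spirit of the potential argument of~\cite{DMM26}. Consider all calls generated by $\Mate(v',\tau)$ for $v'\in V$. For $s<\tau$, let $a_v(s)$ be the number of these calls that have the form $\Mate(v,s')$ with $s'>s$. Such a call scans as far as time $s$ iff $v\in F_s$. Therefore
\begin{equation}\label{eq:calls}
a_v(s)=1+\sum a_u(s'),
\end{equation}
where the sum is over the rings of edges $uv$ at times $s'\in(s,\tau)$ with $u\in F_{s'}$. In particular, $a_v(s)$ depends only on the set $A$ of nodes that are free just after time $s$, and on the ordered list of rings in $(s,\tau)$.

\begin{claim}\label{cl:calls}
Fix $A$ and the multiset $\mathcal R$ of these rings, and order $\mathcal R$ uniformly at random. For every node $v$, free or not, we have $\E[a_v]\le1+\deg_{\mathcal R}(v,A)$. Here $\deg_{\mathcal R}(v,A)$ counts the rings in $\mathcal R$ that join $v$ to a node of $A$.
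\end{claim}

\begin{proof}
We use induction on $|\mathcal R|$; the empty case is clear. Condition on the first ring $f$, and let $A_f$ be the set of free nodes after it. For $u\in A$, put $y_u=\deg_{\mathcal R}(u,A\setminus\{v\})$.

By induction, the terms of \eqref{eq:calls} other than the one for $f$ have expected sum at most $1+\deg_{\mathcal R-f}(v,A_f)$. There is a term for $f$ only if $f=uv$ with $u\in A$. In that case $v\notin A_f$, so by induction this term has expectation at most $1+y_u$. Hence
\[
\E[a_v]\le1+\frac1{|\mathcal R|}\Bigl(\sum_{f\in\mathcal R}\deg_{\mathcal R-f}(v,A_f)+\sum_{uv\in\mathcal R:\,u\in A}(1+y_u)\Bigr).
\]
A ring $uv$ with $u\in A$ is absent from the count $\deg_{\mathcal R-f}(v,A_f)$ for at least $1+y_u$ choices of $f$. These are the ring itself, and the $y_u$ rings that would match $u$ to another node. So the expression in parentheses is at most $|\mathcal R|\deg_{\mathcal R}(v,A)$.
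\end{proof}

Let $\varphi_v(s)$ be the total rate of the edges of $J$ that join $v$ to $F_s$. The rings after time $s$ are independent of the past, and given their multiset they come in uniformly random order. Since $A\subseteq F_s$, Claim~\ref{cl:calls} shows that $a_v(s)$ has expectation at most $1+\tau\varphi_v(s)$, given all points up to and including time $s$.

Time $s$ at node $v$ is scanned exactly $\mathbf 1[v\in F_s]\,a_v(s)$ times. Both $F_s$ and $\varphi_v(s)$ depend only on points strictly before $s$. Integrating against the intensity of the points, we see that the expected scanning cost at $v$ is at most
\[
c(v)\int_0^\tau\E\bigl[\mathbf 1[v\in F_s]\,(1+\tau\varphi_v(s))\bigr]\,ds.
\]
Finally, $\int_0^\tau\E[\mathbf 1[v\in F_s]\,\varphi_v(s)]\,ds$ is the probability that $v$ is matched by time $\tau$, which is at most $1$. The cost at $v$ is thus at most $2\tau c(v)$. Summing over $v$ proves (b).\qed

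\begin{thebibliography}{KMNT20}
\small

\bibitem[ABRR25]{ABRR25} A.~Azarmehr, S.~Behnezhad, M.~Roghani, and A.~Rubinstein. Tight pair query lower bounds for matching and earth mover's distance. arXiv:2510.16351, 2025.

\bibitem[AG18]{AG18} K.~J.~Ahn and S.~Guha. Access to data and number of iterations: Dual primal algorithms for maximum matching under resource constraints. \emph{ACM Trans. Parallel Comput.}, 2018.

\bibitem[AKLY16]{AKLY16} S.~Assadi, S.~Khanna, Y.~Li, and G.~Yaroslavtsev. Maximum matchings in dynamic graph streams and the simultaneous communication model. \emph{SODA}, 2016.

\bibitem[Ass24]{Ass24} S.~Assadi. A simple $(1-\eps)$-approximation semi-streaming algorithm for maximum (weighted) matching. \emph{SOSA}, 2024.

\bibitem[AYZ95]{AYZ95} N.~Alon, R.~Yuster, and U.~Zwick. Color-coding. \emph{J. ACM}, 1995.

\bibitem[Beh21]{Beh21} S.~Behnezhad. Time-optimal sublinear algorithms for matching and vertex cover. \emph{FOCS}, 2021. arXiv:2106.02942.

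\bibitem[BKS23a]{BKS23a} S.~Bhattacharya, P.~Kiss, and T.~Saranurak. Sublinear algorithms for $(1.5+\eps)$-approximate matching. \emph{STOC}, 2023.

\bibitem[BKS23b]{BKS23b} S.~Bhattacharya, P.~Kiss, and T.~Saranurak. Dynamic $(1+\eps)$-approximate matching size in truly sublinear update time. \emph{FOCS}, 2023. arXiv:2302.05030.

\bibitem[BRR23a]{BRR23a} S.~Behnezhad, M.~Roghani, and A.~Rubinstein. Sublinear time algorithms and complexity of approximate maximum matching. \emph{STOC}, 2023. arXiv:2211.15843.

\bibitem[BRR23b]{BRR23b} S.~Behnezhad, M.~Roghani, and A.~Rubinstein. Local computation algorithms for maximum matching: New lower bounds. \emph{FOCS}, 2023. arXiv:2311.09359.

\bibitem[BRR24]{BRR24} S.~Behnezhad, M.~Roghani, and A.~Rubinstein. Approximating maximum matching requires almost quadratic time. \emph{STOC}, 2024. arXiv:2406.08595.

\bibitem[BRRS23]{BRRS23} S.~Behnezhad, M.~Roghani, A.~Rubinstein, and A.~Saberi. Beating greedy matching in sublinear time. \emph{SODA}, 2023. arXiv:2206.13057.

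\bibitem[Cla95]{Cla95} K.~L.~Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. \emph{J. ACM}, 1995.

\bibitem[CR26]{CR26} E.~Cohen and M.~Roghani. Optimal LCA and sublinear estimation for bipartite matching in $\Delta^{O(1/\eps)}$ queries. arXiv:2611.06024, 2026.

\bibitem[DMM26]{DMM26} M.~Dalirrooyfard, K.~Makarychev, and S.~Mitrovi\'c. A simple average-case analysis of recursive randomized greedy MIS. arXiv:2604.01462, 2026.

\bibitem[KMNT20]{KMNT20} M.~Kapralov, S.~Mitrovi\'c, A.~Norouzi-Fard, and J.~Tardos. Space efficient approximation to maximum matching size from uniform edge samples. \emph{SODA}, 2020.

\bibitem[LRY17]{LRY17} R.~Levi, R.~Rubinfeld, and A.~Yodpinyanee. Local computation algorithms for graphs of non-constant degrees. \emph{Algorithmica}, 2017.

\bibitem[McG05]{McG05} A.~McGregor. Finding graph matchings in data streams. \emph{APPROX-RANDOM}, 2005.

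\bibitem[MRT25]{MRT25} S.~Mahabadi, M.~Roghani, and J.~Tarnawski. A 0.51-approximation of maximum matching in sublinear $n^{1.5}$ time. \emph{ICALP}, 2025. arXiv:2506.01669.

\bibitem[NO08]{NO08} H.~N.~Nguyen and K.~Onak. Constant-time approximation algorithms via local improvements. \emph{FOCS}, 2008.

\bibitem[ORRR12]{ORRR12} K.~Onak, D.~Ron, M.~Rosen, and R.~Rubinfeld. A near-optimal sublinear-time algorithm for approximating the minimum vertex cover size. \emph{SODA}, 2012.

\bibitem[PR07]{PR07} M.~Parnas and D.~Ron. Approximating the minimum vertex cover in sublinear time and a connection to distributed algorithms. \emph{Theor. Comput. Sci.}, 2007.

\bibitem[YYI12]{YYI12} Y.~Yoshida, M.~Yamamoto, and H.~Ito. Improved constant-time approximation algorithms for maximum matchings and other optimization problems. \emph{SIAM J. Comput.}, 2012. Preliminary version in \emph{STOC}, 2009.

\end{thebibliography}
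\end{document}
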